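# Minimal cutsets for first passage percolation are flat in every direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider first passage percolation on $\mathbb Z^d$, $d\ge3$, and the cutset of minimal capacity spanning a planar contour of diameter $N$. At the macroscopic scale, minimal cutsets solve an anisotropic Plateau problem whose integrand is the flow constant $\nu$. This does not determine their shape, because the problem may have many solutions. We prove that the Wulff crystal of $\nu$ has no corner. It follows that the flat surface is the only solution, and that the height of the minimal cutset is almost surely $o(N)$. This holds in every dimension $d\ge 3$ and in every direction, with no assumption on the curvature of $\nu$ or on the strength of the disorder. The capacities may have, for instance, any positive Lipschitz density on a compact subinterval of $(0,\infty)$.

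## 1. First definitions and main results

We define the discrete objects in Section 1.1 and their continuous counterparts in Section 1.2. The results are stated in Section 1.3.

### 1.1. Discrete cutsets and flows

Let $d\ge3$. The edges of $\mathbb Z^d$ carry independent capacities $t(e)$ with common law $\Lambda$. For an oriented edge $e=\langle x,y\rangle$ we set $\vec e=y-x$. The boundary of a set $A\subset\mathbb Z^d$ is
$$\partial A=\{\langle x,y\rangle : x\notin A,\ y\in A\}.$$
An unoriented edge is said to belong to $\partial A$ if one of its orientations does. The capacity and the vector area of a finite set $\mathcal E$ of oriented edges are
$$V(\mathcal E)=\sum_{e\in\mathcal E}t(e),\qquad \vec a(\mathcal E)=\sum_{e\in\mathcal E}\vec e .$$

For $v\ne0$ let $H(v)=\{x: v\cdot x>0\}$. Let $\Omega$ be a bounded convex open set containing the origin. A set $A\subset \mathbb Z^d$ is *admissible* if it coincides with $H(v)$ outside $N\Omega$. Its *cutset* $\partial_NA$ consists of the edges of $\partial A$ having an endpoint in $N\Omega$. We define
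$$\phi_N(\Omega,v)=\min\{V(\partial_NA): A\text{ admissible}\},$$
and we call $A$ *minimal* if it achieves the minimum. By the max-flow min-cut theorem, $\phi_N(\Omega,v)$ is the maximal flow between the two parts into which $v^\perp$ divides the boundary of $N\Omega$. Minimal sets are also the ground states of the disordered ferromagnet with Dobrushin boundary conditions.

### 1.2. The limiting objects

The flow constant $\nu(v)$ is the asymptotic minimal capacity per unit area of a cutset normal to $v$ (see Section 2.1). We extend it by homogeneity to a convex function on $\mathbb R^d$. It is the support function of the Wulff crystal
$$\mathcal W=\{\xi\in\mathbb R^d:\ \xi\cdot v\le\nu(v)\text{ for all }v\},$$
which is the set of values that a continuous stream may take. For $\xi\in\partial\mathcal W$, the normal cone at $\xi$ is the closed convex cone
$$K(\xi)=\{v\in\mathbb R^d:\ \xi\cdot v=\nu(v)\}.$$
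We say that $\xi$ is a *corner* if $K(\xi)$ has nonempty interior.

The continuous capacity of a set $F$ of locally finite perimeter is the integral of $\nu(n_F)$ over its reduced boundary, where $n_F$ is the inner unit normal. Suppose that $\xi$ is a corner and that $v$ is interior to $K(\xi)$. By the divergence theorem, every compactly supported perturbation of $H(v)$ with small slopes has the same continuous capacity as $H(v)$. The continuous problem then does not even force minimal cutsets to be close to a hyperplane. This happens for constant capacities, since $\mathcal W$ is then a cube.

### 1.3. Main results

Let $g$ be a standard Gaussian variable.

**Hypothesis (H1).** *The law $\Lambda$ is that of $\psi(g)$, where $\psi:\mathbb R\to[t_-,t_+]$ is nondecreasing and has a Lipschitz derivative, and $0<t_-<t_+<\infty$.*

**Hypothesis (H2).** *We have $\mathbb P(\psi'(g)=0)<1-p_c(d)$, where $p_c(d)$ is the critical parameter of bond percolation on $\mathbb Z^d$.*

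Both hypotheses hold for every law having a positive Lipschitz density on $[t_-,t_+]$, such as the uniform law, whatever the ratio $t_+/t_-$. Note that $\psi'$ is bounded.

**Theorem 1.1 (Absence of corners).** *Under (H1) and (H2), the Wulff crystal has no corner. Equivalently, $\nu$ is not linear on any nonempty open set.*

**Theorem 1.2 (Flatness of the minimal cutsets).** *Suppose (H1) and (H2). For every unit vector $v$ and every $\Omega$ as above, almost surely, every sequence $(A_N)$ of minimal sets satisfies*
$$\lim_{N\to\infty}\ \frac1N\max\{|v\cdot x| : x\text{ is an endpoint of an edge of }\partial A_N\}=0 .$$

**Corollary 1.3 (Continuous minimal cutsets).** *Suppose (H1) and (H2).*

1. *For every $v\neq 0$, the half-space $H(v)$ is, up to null sets, the unique minimizer of the continuous capacity among the sets that differ from it in a bounded region.*
2. *If $\mathbf f$ is a vector of the canonical basis, then $\nu(v)>\nu(\mathbf f)\,\mathbf f\cdot v$ for every $v\notin\mathbb R_+\mathbf f$. Hence the continuous minimal cutsets between the bottom and the top of a straight box are its horizontal sections.*
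3. *The crystal $\mathcal W$ is not a polytope.*

**Remark.** We do not prove that $\nu$ is strictly convex: normal cones of dimension between $2$ and $d-1$ are not excluded. Such cones do not affect the problem with a planar contour, where the boundary condition leaves no room for surfaces that are invariant along a line. Our proof gives no rate in Theorem 1.2.

## 2. Background

Constants $c,C>0$ depend only on $d$, $\psi$ and the directions $p_1,\dots,p_d,w$ fixed in Sections 5 and 6. We write $Q_n(x)=x+[-n,n]^d$. Until Section 7, $\Omega$ is the unit Euclidean ball. We then write $\mathbb B_N=N\Omega$ and $\phi_N(v)=\phi_N(\Omega,v)$. All admissible sets have the same vector area $\vec a_N(v)=\vec a(\partial_NA)$. For a unit vector $v$, we have $N^{1-d}\vec a_N(v)\to\alpha_{d-1}v$, where $\alpha_{d-1}$ is the volume of the unit ball of $\mathbb R^{d-1}$.

### 2.1. Probabilistic background

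The study of maximal flows in this model goes back to Kesten [11]. Cerf and Théret [3] proved that the minimal cutsets in a domain approach the set of solutions of the continuous problem, and they raised the question of uniqueness of these solutions.

On the height of minimal cutsets, Dembin and Garban [7] gave a deterministic bound of order $N$ in straight boxes. Bassan, Gilboa and Peled [1] proved localization for $d\ge4$, in a coordinate direction and for a sufficiently concentrated law. Dembin, Elboim, Hadas and Peled [6] obtained power-law bounds in a harmonic model, whose surface energy is exactly quadratic in the slope. In periodic continuous media, strict convexity of the effective surface tension is known [4]. For $d=2$, where cutsets are dual paths, a recent preprint [14] proves strict convexity for exponential weights. We do not use it. Flat pieces caused by a large atom of $\Lambda$ were discovered by Durrett and Liggett [8].

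We use the following facts, valid for every bounded law; see [15] and [3, Section 2.3]. Let $P$ be a hyperrectangle normal to a unit vector $v$, and let $h>0$. Consider the maximal flow between the two halves of the boundary of the cylinder $N(P+[-h,h]v)$. Divided by $N^{d-1}\mathcal H^{d-1}(P)$, it converges to $\nu(v)$ almost surely and in $L^1$. The function $\nu$ is convex and has the symmetries of the lattice. It is a norm if $\Lambda(\{0\})<1-p_c(d)$.

By tiling $\Omega\cap v^\perp$ with the bases of small cylinders, we obtain, almost surely and in expectation,
$$\limsup_{N\to\infty}N^{1-d}\phi_N(\Omega,v)\le\nu(v)\,\mathcal H^{d-1}(\Omega\cap v^\perp).\tag{2.1}$$

### 2.2. Stationary streams

A *stream* is an antisymmetric function $\sigma$ of the oriented edges that satisfies $|\sigma(e)|\le t(e)$ and the node law at every vertex. When a function is evaluated at an edge, it is evaluated at its midpoint.

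**Lemma 2.1.** *Let the law of the capacities be bounded, and let $\zeta\in\mathcal W$. There is a stream $\sigma^\zeta$, which is a translation covariant measurable function of $t$, such that $\mathbb E\sigma^\zeta(e)=\zeta\cdot\vec e$. Almost surely, the following holds for every smooth compactly supported $\chi$. If $A_N/N$ converges to $F$ in $L^1$ near the support of $\chi$, possibly along a subsequence, then*
$$N^{1-d}\sum_{e\in\partial A_N}\chi(e/N)\,\sigma^\zeta(e)\longrightarrow-\int_F\zeta\cdot\nabla\chi .\tag{2.2}$$

*Proof.* Let $\mathcal W'$ be the set of the means of the random streams that are jointly stationary with $t$. It is convex and compact.

Take a maximal stream in a cylinder of axis $v$, of side $N$ and of height $2\varepsilon N$. Its flux through each section normal to $v$ is at least the maximal flow minus $C\varepsilon N^{d-1}$. Look at this stream from a uniformly chosen vertex of the cylinder. As $N\to\infty$, any limit point is a stationary stream whose mean $\zeta'$ satisfies $\zeta'\cdot v\ge\nu(v)-C\varepsilon$. The support function of $\mathcal W'$ therefore dominates $\nu$, so that $\mathcal W\subset\mathcal W'$. Taking the conditional expectation given $t$, we get a function of $t$.

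Set $\bar\sigma(x)=\frac12\sum_{y\sim x}\sigma^\zeta(\langle x,y\rangle)(y-x)$. By the node law, the left side of (2.2) equals
$$-N^{-d}\sum_{x\in A_N}\nabla\chi(x/N)\cdot\bar\sigma(x)+O(1/N).$$
By the ergodic theorem, the bounded field $\bar\sigma(N\,\cdot)$ almost surely converges weakly to $\zeta$. ∎

### 2.3. Some geometric tools

We use the compactness theorem for sets of finite perimeter, and a discrete version of the classical density estimates [10].

For $n$ a power of $2$, the cubes $Q_n(y)$, $y\in n\mathbb Z^d$, are called *$n$-cubes*. The *state* of a cube is full, empty or mixed, according to whether it is contained in $A$, is disjoint from $A$, or neither. Let $Z_n(A)$ be the list of the states of the $n$-cubes meeting $\mathbb B_N$.

**Lemma 2.2.** *Let $A$ be minimal for some capacities in $[t_-,t_+]$, and let $1\le n\le N$.*

1. *Every cube $Q_n(x)$ contains at most $Cn^{d-1}$ edges of $\partial A$.*
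2. *If $x\in A$, then $|A\cap Q_n(x)|\ge cn^d$. The same holds for $A^c$.*
3. *At most $C(N/n)^{d-1}$ mixed $n$-cubes meet $\mathbb B_N$. As the capacities vary, $Z_n(A)$ takes at most $\exp(C(N/n)^{d-1})$ values.*

*Proof.* For (1), replace $A$ by $H(v)$ in the cube.

For (2), suppose first that $Q_{n/2}(x)$ contains a point $y\in H(v)\setminus\mathbb B_N$. Then $A$ contains the lattice points of the wedge $y+\{z:z\cdot v\ge0,\ z\cdot y\ge0\}$. Its angle is at least $\pi/2$, and the bound follows.

Otherwise we may remove $A\cap Q_j(x)$ from $A$ for any $j\le n/2$. Set $b_j=|A\cap Q_j(x)|$. The isoperimetric inequality and minimality give
$$b_j^{(d-1)/d}\le C|\partial(A\cap Q_j(x))|\le C(b_{j+1}-b_j).$$
Thus $b_j\ge cj^d$. The argument for $A^c$ is the same.

For (3), by (2) and the relative isoperimetric inequality, the double of a mixed $n$-cube contains at least $cn^{d-1}$ boundary edges. This bounds the number of mixed cubes. Each $n$-cube is contained in a $2n$-cube. Hence, given $Z_{2n}$, there are at most $\exp(C(N/n)^{d-1})$ choices for $Z_n$. We multiply these bounds over the dyadic scales. ∎

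### 2.4. Entropy and Brownian drifts

Let $B$ be a finite-dimensional Brownian motion in a filtration $(\mathcal F_s)_{0\le s\le1}$. Let $\operatorname{Ent}$ denote relative entropy with respect to the law of $B_1$. We use two results of Föllmer [9]; see also Lehec [12].

**(E1)** If $b$ is bounded and progressively measurable, the law of $B_1-\int_0^1b_s\,ds$ has entropy at most $\frac12\mathbb E\int_0^1|b_s|^2ds$.

**(E2)** If $\operatorname{Ent}(\mu)<\infty$, there is a drift $b$ adapted to $B$ such that $B_1-\int_0^1b_s\,ds$ has law $\mu$ and $\frac12\mathbb E\int_0^1|b_s|^2ds=\operatorname{Ent}(\mu)$.

The drift in (E2) is adapted to $B$ itself because Föllmer's equation has smooth coefficients before time $1$, so that pathwise uniqueness holds.

## 3. Organization of the proof

In Sections 4 to 6 we suppose that $\xi$ is a corner. Let $\delta(n)$ be the largest decrease of the mean maximal flow, per unit area, that can be obtained by changing the law of the environment with one unit of entropy for each area $n^{d-1}$. We prove two incompatible estimates on $\delta$.

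In Section 4 we relate $\delta$ to the *overlap* of a random cutset, which measures how well its edges can be predicted while the capacities are gradually revealed.

In Section 5 we study the exposed directions of the cone $K(\xi)$. In these directions minimal cutsets are locally flat, so their position at precision $n$ carries little entropy. We deduce that they can be confined at scale $n$ at a cost $o(\delta(n))$ per unit area. We also obtain $\delta(n)\ge cn^{-d/2}$.

In Section 6 we use $d$ independent families of confined cutsets to graft a bounded piece of any cutset onto a plane. This is where we need $K(\xi)$ to have full dimension. Since the plane is so nearly optimal, the overlap must be concentrated on rare pieces. By selecting these pieces we obtain $\delta(n/L)\ge cL^{d-1}\delta(n)$. As $d-1>d/2$, this is a contradiction. The theorems follow in Section 7.

Several ingredients are classical. Perturbing the weights near a minimizer goes back to Wehr and Aizenman [16] and to Newman and Piza [13]. For a minimal set, our overlap is the Clark–Ocone expression of the variance of the maximal flow; see Chatterjee [5] for the link between variance and overlap. Unions and intersections of translates of a minimizer are the basic tool of Caffarelli and de la Llave [2] in periodic media.

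## 4. Study of the lower deviations

### 4.1. Reduced capacities

Let $\sigma=\sigma^\xi$. We define
$$r(e)=t(e)-\sigma(e)\ge0,\qquad R(\mathcal E)=\sum_{e\in\mathcal E}r(e).$$
By the node law, if $A\triangle A'$ is finite, then
$$V(\partial A\setminus\partial A')-V(\partial A'\setminus\partial A)=R(\partial A\setminus\partial A')-R(\partial A'\setminus\partial A).\tag{4.1}$$
In particular, every random admissible set satisfies
$$\mathbb ER(\partial_NA)=\mathbb EV(\partial_NA)-\xi\cdot\vec a_N(v).\tag{4.2}$$

We write $t(e)=\psi(g(e))$ with independent standard Gaussians $g(e)$. Let $\mu$ be another law for the variables $g(e)$ attached to the edges touching $\mathbb B_N$. We set
$$G_N(\mu,v)=\xi\cdot\vec a_N(v)-\int\phi_N(v)\,d\mu,$$
$$\delta_N(n)=N^{1-d}\sup\big\{G_N(\mu,v): |v|=1,\ \operatorname{Ent}(\mu)\le(N/n)^{d-1}\big\},\qquad\delta(n)=\limsup_{N\to\infty}\delta_N(n).$$
Clearly $\delta(n)\le C$.

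### 4.2. Overlap

From now on $g(e)=B_1(e)$, where the $B(e)$ are independent Brownian motions in a filtration $(\mathcal F_s)$. For a random set $A$ and an unoriented edge $e$, we define
$$m^A_s(e)=\mathbb E\big[\psi'(B_1(e))\mathbf 1_{\{e\in\partial A\}}\,\big|\,\mathcal F_s\big].$$
The *overlap* of $A$ is
$$\Theta_N(A)=\sum_{e\text{ touching }\mathbb B_N}\mathbb E\int_0^1m_s^A(e)^2\,ds .$$
Our first lemma lowers the capacities where $\partial A$ is predicted to be.

**Lemma 4.1.** *There is $\alpha_0>0$ such that the following holds for $0<\alpha\le\alpha_0$. Let $I_s(e)\in\{0,1\}$ be progressively measurable and vanish outside a deterministic finite set of edges. Set*
$$k(e)=\alpha\int_0^1I_s(e)m_s^A(e)\,ds,\qquad\tilde t=\psi(B_1-k),\qquad Y=\sum_e\mathbb E\int_0^1I_s(e)m_s^A(e)^2ds.$$
*Then the law of $B_1-k$ has entropy at most $\alpha^2Y/2$, and*
$$\mathbb E\sum_{e\in\partial A}\big(t(e)-\tilde t(e)\big)\ge\alpha Y/2 .$$

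*Proof.* The first claim is (E1). By (H1), we have $t-\tilde t\ge\psi'(B_1)k-Ck^2$. Conditioning on $\mathcal F_s$ under the integral gives
$$\mathbb E\sum_{e\in\partial A}\psi'(B_1(e))k(e)=\alpha Y.$$
Finally $\mathbb E\sum_ek(e)^2\le\alpha^2Y$, and we take $\alpha_0=1/(2C)$. ∎

The second lemma goes in the opposite direction. It removes the bias of a law $\mu$, and it makes some chosen information $Z$ on the cutset independent of the environment. The price is controlled by the same overlap. Let $A^{\min}(g)$ be a measurable choice of a minimal set for the capacities $\psi(g)$.

**Lemma 4.2.** *Let $Z(g)$ take finitely many values. Let $h$ be at least $\operatorname{Ent}(\mu)$ plus the Shannon entropy of $Z(g)$ under $\mu$. There exist a variable $Z$ independent of $B$ and a set $A=A(Z,B)$ such that $(Z,A)$ has the law of $(Z(g),A^{\min}(g))$ under $\mu$, and*
$$\mathbb ER(\partial_NA)+G_N(\mu,v)\le\sqrt{2h\,\Theta_N(A)}+Ch.$$
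*Here $\mathcal F_s$ is generated by $Z$ and by $B$ up to time $s$.*

*Proof.* Let $\mu_z=\mu(\,\cdot\mid Z(g)=z)$. The average of $\operatorname{Ent}(\mu_z)$ is at most $h$. Sample $Z$ independently of $B$, and apply (E2) to $\mu_Z$. We obtain $k=\int_0^1b_s\,ds$ with $\mathbb E\int_0^1|b_s|^2ds\le2h$. Set $A=A^{\min}(B_1-k)$.

Since $\psi(B_1)\le\psi(B_1-k)+\psi'(B_1)k+Ck^2$, we have
$$\mathbb EV(\partial_NA)\le\int\phi_N(v)\,d\mu+\sum_e\mathbb E\int_0^1b_s(e)m_s^A(e)\,ds+Ch .$$
We conclude by the Cauchy–Schwarz inequality and (4.2). ∎

## 5. Study of the exposed directions

A unit vector $p\in K(\xi)$ is *exposed* if some linear form $l$ is nonnegative on $K(\xi)$ and vanishes there exactly on $\mathbb R_+p$. The section $\{v\in K(\xi):\xi\cdot v=1\}$ is compact and has dimension $d-1$. By Straszewicz's theorem, it is the closed convex hull of its exposed points. We can therefore fix linearly independent exposed vectors $p_1,\dots,p_d$.

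### 5.1. Local flatness

Let $p$ be one of these vectors, and let $A$ be minimal in $\mathbb B_N$ for the direction $p$ and the i.i.d. capacities. An $\ell$-cube is *$\varepsilon$-flat* if, for some $s\in\mathbb R$, the set $A$ coincides in this cube with $\{p\cdot x>s\}$ outside the slab $\{|p\cdot x-s|\le\varepsilon\ell\}$. Let $X(N,\ell,\varepsilon)$ be the number of mixed $\ell$-cubes that meet $\mathbb B_N$ and are not $\varepsilon$-flat.

**Lemma 5.1.** *For every $\varepsilon>0$,*
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\ (\ell/N)^{d-1}\,\mathbb EX(N,\ell,\varepsilon)=0 .$$

*Proof.* The idea is that the local normals must belong to $K(\xi)$. Their average is the exposed vector $p$, so they must all be equal to $p$.

Let $\chi$ be a smooth probability density supported in $(-1,1)^d$, and let $k$ be a power of $2$. For $y\in\mathbb R^d$ we define
$$a_y=k^{-d}\sum_{e\in\partial A}\chi\Big(\frac{e-y}k\Big)\vec e,\qquad c_y=k^{-d}\sum_{e\in\partial A}\chi\Big(\frac{e-y}k\Big)t(e).$$

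*Step 1: Good cubes.* Fix $\eta>0$. We call $Q_k(x)$ *good* if
$$\nu(a_y)\le c_y+\eta/k$$
for all $y\in Q_k(x)$ and for all sets, in place of $A$, that satisfy the bound of Lemma 2.2(1) in $Q_{3k}(x)$. This event depends only on the capacities in $Q_{3k}(x)$.

Almost surely $Q_k(0)$ is good for all large $k$. Indeed, take offending sets $A_k$ and points $y_k$. Along a subsequence, $A_k/k$ converges in $L^1((-3,3)^d)$, the points $y_k/k$ converge, and $ka_{y_k}$ converges to a vector $a$. Since $t\ge\sigma^\zeta$, formula (2.2) gives $\liminf kc_{y_k}\ge\zeta\cdot a$ for all $\zeta$ in a countable dense subset of $\mathcal W$. Thus $\liminf kc_{y_k}\ge\nu(a)$, a contradiction. The probability $\pi_k$ that a $k$-cube is bad therefore tends to $0$.

Set $J=(N/k)^{d-1}$. Consider the $k$-cubes whose center is within $L^\infty$ distance $3k$ of the center of a mixed $k$-cube meeting $\mathbb B_N$. By Lemma 2.2, this collection has at most $CJ$ elements and takes at most $e^{CJ}$ values. By finite range dependence, it contains more than $\eta J$ bad cubes with probability at most $e^{CJ}\pi_k^{c\eta J}$. If $k$ is large, this tends to $0$ as $N\to\infty$.

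*Step 2: The normals are close to $p$.* In this step we define $a_y$ and $c_y$ with $\partial_NA$ instead of $\partial A$. Wherever the new $c_y$ is nonzero, the two definitions agree, except within distance $Ck$ of the contour $p^\perp\cap\partial\mathbb B_N$. That region has volume $O(N^{d-2})$.

We have $\int a_y\,dy=\vec a_N(p)$, $\int c_y\,dy=\phi_N(p)$ and $|a_y|\le C/k$. Since $\xi\cdot p=\nu(p)$, Step 1 and (2.1) give
$$\limsup_{N\to\infty}N^{1-d}\,\mathbb E\int\big(\nu(a_y)-\xi\cdot a_y\big)dy\le C\eta$$
for all large $k$.

Let $l$ be the form exposing $p$. For every $\eta'>0$ there are $C_1,C_2$, depending on $\eta'$, such that for all $a\in\mathbb R^d$,
$$\operatorname{dist}(a,\mathbb R_+p)\le\eta'|a|+C_1l(a)+C_2\big(\nu(a)-\xi\cdot a\big).$$
To see this, work on the unit sphere. Choose $C_1$ so that the first two terms suffice in a neighborhood of $K(\xi)$. Then choose $C_2$ for the complement of this neighborhood.

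We integrate this inequality. Since $l(\vec a_N(p))=o(N^{d-1})$ and $\int|a_y|\,dy\le CN^{d-1}$, we obtain
$$\lim_{k\to\infty}\limsup_{N\to\infty}N^{1-d}\,\mathbb E\int\operatorname{dist}(a_y,\mathbb R_+p)\,dy=0.\tag{5.1}$$

*Step 3: Conclusion.* Let $k=\gamma\ell$, where $\gamma$ is a negative power of $2$. We claim that if $\gamma$ is small and $k$ is large, depending on $\varepsilon$, then
$$\int_{Q_{3\ell}(x)}\operatorname{dist}(a_y,\mathbb R_+p)\,dy\le\gamma\ell^{d-1}\tag{5.2}$$
implies that $Q_\ell(x)$ is $\varepsilon$-flat.

Otherwise, take counterexamples with $\gamma\to0$ and $k\to\infty$, and rescale them by $\ell$. A subsequence converges in $L^1((-3,3)^d)$ to a set $F$, and the measure $D\mathbf 1_F$ takes its values in $\mathbb R_+p$. Hence $F$ is the trace of a half-space $\{p\cdot x>s\}$. By Lemma 2.2(2), the counterexamples are eventually $\varepsilon$-flat, which is absurd.

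Fix such a $\gamma$. Only $O(N^{d-2})$ cubes lie near the contour. For the others, (5.1) and Markov's inequality bound the number of cubes violating (5.2). ∎

### 5.2. Confinement

We describe a family of confined cutsets as the level sets of a function $u$. We say that $u:\mathbb Z^d\to\mathbb R$ is a *lamination of slope $q$* if $u(x)-q\cdot x$ is a translation covariant function of $B$.

**Proposition 5.2.** *We have $\delta(n)\ge cn^{-d/2}$ for all large powers $n$ of $2$. Moreover, for every $\varepsilon>0$ and every large enough power $n$ of $2$, there are laminations $u_1,\dots,u_d$ of slopes $q_1,\dots,q_d$ such that, for every oriented edge $e=\langle x,y\rangle$,*
$$|q_i-p_i|\le\varepsilon,\qquad|u_i(x)-q_i\cdot x|\le Cn,\qquad\mathbb E\big[r(e)\,(u_i(y)-u_i(x))_+\big]\le\varepsilon\,\delta(n).$$
*The constant $C$ does not depend on $\varepsilon$.*

*Proof.* Let $p=p_i$, let $\eta>0$ be small, and set $J=(N/n)^{d-1}$.

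*Step 1: A description of small entropy.* Let $L$ be a large power of $2$, and let $\ell=Ln$. We let $Z$ record $Z_\ell(A^{\min})$. For each mixed $\ell$-cube meeting $\mathbb B_N$, it also records whether the cube is $(1/L)$-flat, and then

- if it is, the position of the slab, rounded to a multiple of $n$;
- if it is not, the states of the $n$-cubes meeting it.

The Shannon entropy of $Z$ is at most
$$C(N/\ell)^{d-1}\log L+CL^d\,\mathbb EX(N,\ell,1/L).$$
By Lemma 5.1, this is at most $\eta J$ if we take first $L$, then $n$, then $N$ large.

The variable $Z$ determines $A^{\min}$ outside a set $\mathcal U(Z)$, made of slabs and of mixed $n$-cubes. By Lemma 2.2,
$$|\mathcal U(Z)|\le CnN^{d-1},\tag{5.3}$$
with $C$ independent of $L$.

*Step 2: The overlap.* We apply Lemma 4.2 with $\mu$ the standard Gaussian law. It gives a pair $(Z,A)$, and we write $\Theta=\Theta_N(A)$. By (2.1),
$$\mathbb ER(\partial_NA)\le\sqrt{2\eta J\Theta}+C\eta J+o(N^{d-1}).\tag{5.4}$$

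By (H2), the capacities $\psi'(B_1(e))$ have a positive flow constant. Applying Lemma 2.1 to these capacities, we get
$$\mathbb E\sum_{e\in\partial_NA}\psi'(B_1(e))\ge cN^{d-1}.$$
By (5.3), given $Z$, at most $CnN^{d-1}$ edges can belong to $\partial_NA$. Since $m^A_s(e)$ is a martingale, the Cauchy–Schwarz inequality gives
$$\Theta\ge\sum_{e\text{ touching }\mathbb B_N}\mathbb E\,m_0^A(e)^2\ge cN^{d-1}/n=cn^{d-2}J.\tag{5.5}$$
For $N$ large, (5.4) thus becomes $\mathbb ER(\partial_NA)\le C\sqrt{\eta J\Theta}$.

We now apply Lemma 4.1 on all the edges touching $\mathbb B_N$, with $\alpha=\sqrt{J/\Theta}$. By (5.5), $\alpha\le\alpha_0$ for $n$ large. The entropy is at most $J$. The set $A$ is a competitor for the modified capacities, so (4.2) gives, for $\eta$ small,
$$N^{d-1}\delta_N(n)\ge\tfrac12\sqrt{J\Theta}-\mathbb ER(\partial_NA)\ge\tfrac14\sqrt{J\Theta}.$$
With (5.5), this proves $\delta(n)\ge cn^{-d/2}$. It also shows that, for all large $N$,
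$$\mathbb ER(\partial_NA)\le C\sqrt\eta\,\delta(n)N^{d-1}.\tag{5.6}$$

*Step 3: Averaging the translates.* Since $Z$ is independent of $B$, we can fix a value $z$ for which $A(z,B)$ satisfies (5.6). For $j\in\mathbb Z^d$, let $\tau_jB$ be the environment seen from $j$, and set
$$A^j=j+A(z,\tau_jB),\qquad H^j=j+H(p).$$
Let $\mathcal A=\alpha_{d-1}N^{d-1}$ and $q=\vec a_N(p)/\mathcal A$. We define
$$u(x)=q\cdot x+\frac1{\mathcal A}\sum_{j\in\mathbb Z^d}\big(\mathbf 1_{A^j}(x)-\mathbf 1_{H^j}(x)\big).$$
This is a lamination of slope $q$, and $|q-p|\le\varepsilon$ for $N$ large.

The terms with $x-j\notin \mathcal U(z)$ are deterministic, and their sum does not depend on $x$. By (5.3), after subtracting a constant from $u$, we have $|u(x)-q\cdot x|\le Cn$.

By the choice of $q$, for $e=\langle x,y\rangle$,
$$u(y)-u(x)=\frac1{\mathcal A}\sum_{j:\ e\text{ touches }j+\mathbb B_N}\big(\mathbf 1_{A^j}(y)-\mathbf 1_{A^j}(x)\big).$$
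By stationarity, $\mathbb E[r(e)(u(y)-u(x))_+]\le\mathbb ER(\partial_NA)/\mathcal A$. We conclude with (5.6), choosing $\eta$ small. ∎

## 6. Comparison between two scales

**Proposition 6.1.** *There is $c>0$ such that, for every large power $L$ of $2$ and every power $n$ of $2$ larger than some $n_0(L)$,*
$$\delta(n/L)\ge cL^{d-1}\delta(n).$$

In this section $\varepsilon>0$ is small, $n$ is large depending on $\varepsilon$, and $\delta=\delta(n)$. We use the laminations of Proposition 5.2. The constants $c,C$ depend neither on $\varepsilon$ and $n$, nor on the integer $M$ introduced in Section 6.3.

### 6.1. Grafting

We fix $w\in\mathbb Z^d$ in the interior of the cone generated by $p_1,\dots,p_d$. Multiplying each $u_i$ by a factor in $[c,C]$, we may assume that $q_1+\dots+q_d=w$. Let $U$ be uniform on $[0,1]$, independent of $B$ and $\mathcal F_0$-measurable.

For an integer $\ell\ge n$ and $x\in w^\perp\cap\mathbb Z^d$, we define a random half-space and a random orthant:
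$$\Pi(\ell)=\Big\{y:\ \sum_iu_i(y)>\kappa\ell+Un\Big\},$$
$$O(x,\ell)=\{y:\ u_i(y)>q_i\cdot x-\kappa\ell+Un\text{ for all }i\}.$$

The $q_i$ form a basis, uniformly for $\varepsilon$ small. Hence there are constants $\kappa,\kappa'\in\mathbb N$ such that, deterministically,
$$Q_{2\ell}(x)\subset O(x,\ell)\setminus\Pi(\ell)\subset Q_{\kappa'\ell}(x).\tag{6.1}$$
We choose $\kappa$ so large that, in addition, $\partial\Pi(\ell)$ lies in the slab $\Sigma(\ell)=\{\kappa\ell/2<w\cdot y<2\kappa\ell\}$, and this slab does not meet $Q_{2\ell}(x)$.

We call $W(x,\ell)=Q_{\kappa'\ell+1}(x)$ the *window* of $x$. Let $\mathbb L=5\kappa'(w^\perp\cap\mathbb Z^d)$. The windows of the points of $\ell\mathbb L$ are disjoint.

Given $B$, an edge $\langle y,y'\rangle$ belongs to the boundary of $\{u_i>s+Un\}$ with probability at most $(u_i(y')-u_i(y))_+/n$. This can only happen within distance $Cn$ of a fixed hyperplane. The same holds for $\sum_iu_i$. Therefore, for every cube $Q$ of side $\ell'\ge n$,
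$$\mathbb ER(\partial\Pi(\ell)\cap Q)+\mathbb ER(\partial O(x,\ell)\cap Q)\le C\varepsilon\delta\,(\ell')^{d-1}.\tag{6.2}$$

Given arbitrary sets $A_x$, $x\in\ell\mathbb L$, their *graft at scale $\ell$* is
$$\widehat A=\Pi(\ell)\cup\bigcup_{x\in\ell\mathbb L}\big(O(x,\ell)\cap A_x\big).$$
The oriented boundary of a union or of an intersection is contained in the union of the oriented boundaries. Together with (6.1), this gives
$$\widehat A=A_x\text{ in }Q_{2\ell}(x),\qquad\partial\widehat A\setminus\partial\Pi(\ell)\subset\bigcup_x\big(\partial O(x,\ell)\cup\partial A_x\big)\cap W(x,\ell).\tag{6.3}$$

### 6.2. A sheet with a large overlap

A *sheet* is a random set $F$ such that $F\triangle H(w)$ lies in a deterministic slab normal to $w$, and the law of $(F,B)$ is invariant under $n\mathbb L$. Its *cost* is
$$\rho(F)=\lim_{N\to\infty}N^{1-d}\,\mathbb ER(\partial_NF).$$
By periodicity, $\mathbb ER(\partial F\cap Q)\le C\rho(F)(\ell')^{d-1}$ for every cube $Q$ of side $\ell'\ge n$.

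Replacing $F$ by $H(w)$ outside $\mathbb B_N$ changes $\partial_NF$ by $O(N^{d-2})$ edges. Hence (4.2) gives
$$\rho(F)=\lim_{N\to\infty}N^{1-d}\big(\mathbb EV(\partial_NF)-\xi\cdot\vec a_N(w)\big).$$
The stream, which is not a local function of the capacities, has disappeared from this formula. This has an important consequence.

**Localization.** *Let $\Sigma$ be a slab containing $\partial F$. In the construction of $F$, replace the Brownian motions of the edges outside $\Sigma$ by independent copies. The new sheet has the same cost in the true environment.*

Indeed, the joint law of $F$ and of the capacities in $\Sigma$ is unchanged.

**Lemma 6.2.** *There are a sheet $F$, with boundary in $\{|w\cdot y|<Cn\}$, and a number $D>0$ such that the quantities $\mathbb E\int_0^1m_s^F(e)^2ds$ are $n\mathbb L$-periodic and*
$$\lim_{N\to\infty}N^{1-d}\Theta_N(F)=D^2n^{d-1},\qquad\delta+\rho(F)\le CD.$$

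*Proof.* We choose a large $N$, a direction $v$ and a law $\mu$ such that
$$\operatorname{Ent}(\mu)\le(N/n)^{d-1},\qquad G_N(\mu,v)\ge\delta N^{d-1}/2.$$
We apply Lemma 4.2 with $Z(g)=Z_n(A^{\min}(g))$ and $h=C(N/n)^{d-1}$. Since $\delta\ge cn^{-d/2}$ and $d\ge3$, the term $Ch$ is at most $\delta N^{d-1}/4$ for $n$ large. Thus
$$\delta+N^{1-d}\,\mathbb ER(\partial_NA)\le C\big(n^{1-d}N^{1-d}\Theta_N(A)\big)^{1/2}.\tag{6.4}$$

Let $J=\lceil C(N/n)^{d-1}\rceil$ bound the number of mixed $n$-cubes listed in $Z$. Independently for each $x\in n\mathbb L$, we sample a copy $Z_x$ of $Z$ and a uniform index in $\{1,\dots,J\}$. These variables are independent of $B$ and $\mathcal F_0$-measurable. If the index exceeds the number of mixed cubes of $Z_x$, we set $A_x=\varnothing$. Otherwise it designates a cube $Q_n(y)$, and we set
$$A_x=(x-y)+A(Z_x,\tau_{x-y}B).$$
Let $F$ be the graft of these sets at scale $n$. The whole construction is invariant under $n\mathbb L$.

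Every edge of $\partial_NA$ lies in a mixed cube. By (6.3), the overlap of $F$ in $Q_n(x)$ is therefore at least $\Theta_N(A)/J$. The number $D$ defined in the statement thus satisfies
$$D^2n^{d-1}\ge cN^{1-d}\Theta_N(A).$$

The cubes $Q_{\kappa'n+1}(y)$, $y\in n\mathbb Z^d$, have bounded multiplicity. Hence
$$\mathbb ER\big(\partial A_x\cap W(x,n)\big)\le\frac CJ\big(\mathbb ER(\partial_NA)+O(N^{d-2})\big).$$
The error term counts the edges near the contour that do not touch $\mathbb B_N$. With (6.2), (6.3) and $N$ large, we get $\rho(F)\le C\delta+CN^{1-d}\mathbb ER(\partial_NA)$. We conclude with (6.4). ∎

Since $\delta\le CD$, we also have
$$Dn^{d-1}\ge cn^{d/2-1},\tag{6.5}$$
and the right side tends to infinity with $n$.

### 6.3. The overlap is carried by rare pieces

Let $M\ge2$ be an integer. We take $M$ copies $F_1,\dots,F_M$ of the sheet of Lemma 6.2, translated by successive multiples of $\kappa_1nw$. The constant $\kappa_1\in\mathbb N$ is chosen so that their boundaries lie in disjoint slabs. We localize each copy in its slab and give it its own auxiliary variables.

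Let $\ell=\kappa_2Mn$, where $\kappa_2\in\mathbb N$ is a large constant. Then $Q_\ell(0)$ contains at least $c(\ell/n)^{d-1}$ periods of each slab. We let $\Pi$ be the sheet $\Pi(\ell)$ localized in $\Sigma(\ell)$. Properties (6.1), (6.2) and (6.3) remain valid with $\Pi$ in place of $\Pi(\ell)$. The filtration now includes all the additional Brownian motions.

For $x\in\ell\mathbb L$ we define
$$S_{x,k}(s)=\sum_{e\subset Q_\ell(x)}\int_0^sm_{s'}^{F_k}(e)^2\,ds',\qquad y_k=\tfrac12\,\mathbb ES_{x,k}(1).$$
For fixed $x$, the processes $S_{x,1},\dots,S_{x,M}$ are independent. The number $y_k$ does not depend on $x$, and
$$cD^2n^{d-1}\ell^{d-1}\le y_k\le CD^2n^{d-1}\ell^{d-1}.\tag{6.6}$$

**Lemma 6.3.** *If $\varepsilon$ is small enough depending on $M$, and $n$ is large enough, then*
$$\mathbb P\big(S_{x,k}(1)\ge y_k\big)\le\frac1{2M}.$$

*Proof.* The idea is the following. If the overlap is often of its mean size, then a perturbation of bounded density makes it very profitable to graft $F_k$ onto $\Pi$. This is impossible, because $\Pi$ is almost optimal and does not depend on the perturbed edges.

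*Step 1: The perturbation.* We take $x=0$, write $S=S_{0,k}$ and $y=y_k$, and suppose that the conclusion fails. The martingale
$$\mathcal M_s=\sum_{e\subset Q_\ell(0)}\int_0^sm_{s'}^{F_k}(e)\,dB_{s'}(e)$$
has quadratic variation $S$. Let $T$ be the first time at which $S=y$ or $\mathcal M=-2\sqrt{My}$, with $T=1$ if there is no such time.

Since $\mathbb E\mathcal M_T^2\le y$, the event $\mathcal M_T=-2\sqrt{My}$ has probability at most $1/(4M)$. Therefore $\mathbb ES(T)\ge y/(4M)$.

Let $\beta>0$ be a constant depending only on $M$, to be chosen below, and let $\alpha=\beta/\sqrt y$. By (6.5) and (6.6), $\alpha\le\alpha_0$ for $n$ large. We apply Lemma 4.1 to $F_k$, with $I_s(e)=1$ when $s\le T$ and $e\subset Q_\ell(0)$. It gives
$$\mathbb E\sum_{e\in\partial F_k}\big(t(e)-\tilde t(e)\big)\ge\frac{\beta\sqrt y}{8M}\ge\frac{c\beta Dn^{d-1}}M.\tag{6.7}$$

*Step 2: The density.* We change the probability by the density $\exp(\alpha\mathcal M_T-\alpha^2S(T)/2)$. By Girsanov's theorem, the shifted Brownian motions, together with all the auxiliary Brownian motions and variables, then have the original law. By the definition of $T$, this density is at least $1/\lambda$, where
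$$\lambda=\exp\big(2\beta\sqrt M+\beta^2/2\big).$$

Let $\widetilde R$ be the reduced capacity computed from $\tilde t$ and the stream $\sigma^\xi(\tilde t)$, and let $W=W(0,\ell)$. The sheet $\Pi$ does not depend on the shifted motions. Thus (6.2) gives
$$\mathbb E\widetilde R(\partial\Pi\cap W)\le\lambda\,\mathbb ER(\partial\Pi\cap W)\le C\lambda\varepsilon\delta\,\ell^{d-1}.\tag{6.8}$$

*Step 3: Conclusion.* Let $\widehat A=\Pi\cup(O(0,\ell)\cap F_k)$, and let
$$\Delta=V(\partial\widehat A\setminus\partial\Pi)-V(\partial\Pi\setminus\partial\widehat A).$$
Let $\widetilde\Delta$ be the same quantity computed with $\tilde t$. We apply (4.1) in each of the two environments:
$$\Delta\le R(\partial O(0,\ell)\cap W)+R(\partial F_k\cap W),\qquad\widetilde\Delta\ge-\widetilde R(\partial\Pi\cap W).$$

The two environments differ only in $Q_\ell(0)$. There, $\widehat A=F_k$ and $\partial\Pi$ has no edge. Hence $\Delta-\widetilde\Delta$ is the sum appearing in (6.7). Using (6.2), (6.8) and Lemma 6.2, we obtain
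$$\frac{c\beta Dn^{d-1}}M\le CD\ell^{d-1}(1+\lambda\varepsilon).$$
Thus $\beta\le C_0M^d(1+\lambda\varepsilon)$ for a constant $C_0$. This is false if we choose $\beta=3C_0M^d$ and then $\varepsilon\le1/\lambda$. ∎

### 6.4. Selection of the rare pieces

*Proof of Proposition 6.1.* In each window we use the first sheet whose overlap becomes large. This multiplies the overlap and the cost by a factor of order $M$.

*Step 1: The selected sheet.* For $x\in\ell\mathbb L$, let $T_x$ be the first time at which $S_{x,k}=y_k$ for some $k$, and let $k_x$ be the smallest such $k$. If there is no such time, we set $T_x=1$ and $k_x=1$. Let $\widehat A$ be the graft at scale $\ell$ of the sets $A_x=F_{k_x}$ onto $\Pi$.

Reduced capacities are nonnegative. We can therefore bound the cost of the selected sheet by the sum of the costs of the $M$ sheets. By (6.2) and (6.3),
$$\limsup_{N\to\infty}N^{1-d}\,\mathbb ER(\partial_N\widehat A)\le CMD.\tag{6.9}$$

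For $s>T_x$, the index $k_x$ is known. On this event $m_s^{\widehat A}=m_s^{F_{k_x}}$ in $Q_\ell(x)$. The mean overlap accumulated in $Q_\ell(x)$ after $T_x$ is thus
$$Y_0=\sum_{k=1}^M\mathbb E\big[(S_{x,k}(1)-y_k)_+\mathbf 1_{\{k_x=k\}}\big].$$

By Lemma 6.3, with probability at least $1/2$, none of the processes $S_{x,k'}$, $k'\ne k$, reaches its threshold. This event is independent of $S_{x,k}$. Moreover $\mathbb E(S_{x,k}(1)-y_k)_+\ge y_k$. Hence
$$\tfrac12\sum_ky_k\le Y_0\le2\sum_ky_k .$$

*Step 2: The perturbation.* We apply Lemma 4.1 to $\widehat A$, in all the cubes $Q_\ell(x)$, $x\in\ell\mathbb L$, contained in $\mathbb B_N$, and after the times $T_x$. By (6.6), for $N$ large,
$$cMD^2n^{d-1}N^{d-1}\le Y\le CMD^2n^{d-1}N^{d-1}.$$

We take $\alpha=C_*/(Dn^{d-1})$. The constant $C_*$ is independent of $M$, and is so large that $\alpha Y/(2N^{d-1})$ exceeds the right side of (6.9) by at least $MD$. By (6.5), $\alpha\le\alpha_0$ for $n$ large. The resulting law $\mu$ satisfies
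$$\operatorname{Ent}(\mu)\le\alpha^2Y/2\le C_3M(N/n)^{d-1}$$
for a constant $C_3$.

We replace $\widehat A$ by $H(w)$ outside $\mathbb B_N$, which changes $O(N^{d-2})$ edges of the cutset. This set is a competitor for the modified capacities. By (4.2),
$$\liminf_{N\to\infty}N^{1-d}G_N(\mu,w/|w|)\ge MD\ge cM\delta(n).$$

Given $L$ large, we choose $M=\lfloor L^{d-1}/C_3\rfloor$, then $\varepsilon$ as in Lemma 6.3, then $n$ large. The law $\mu$ is allowed in the definition of $\delta_N(n/L)$, and the proposition follows. ∎

## 7. End of the proofs

### 7.1. Proof of Theorem 1.1

Suppose that $\xi$ is a corner. Since $d-1>d/2$, Proposition 6.1 provides $L$ and $n_0$, both powers of $2$, such that
$$\delta(n/L)\ge2L^{d/2}\delta(n)$$
for every power $n\ge n_0$ of $2$. Then $n^{d/2}\delta(n)$ tends to $0$ along the sequence $n=n_0L^j$. This contradicts Proposition 5.2. ∎

### 7.2. Proof of Theorem 1.2

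We choose $\xi\in\mathcal W$ with $\xi\cdot v=\nu(v)$. By Theorem 1.1, the convex cone $K(\xi)$ is orthogonal to some unit vector $z$. In particular $z\cdot v=0$. We use the following observation.

$(*)$ *If $F\triangle H(v)$ is bounded and $z\cdot n_F=0$ almost everywhere on the reduced boundary of $F$, then $F=H(v)$ up to a null set.*

Indeed, $F\triangle H(v)$ is then bounded and invariant under the translations along $z$.

Let $A_N$ be minimal in $N\Omega$. The flux of $\sigma^\xi$ through $\partial_NA_N$ equals its flux through $\partial_NH(v)$. By (2.2), this flux is almost surely equivalent to $\nu(v)\mathcal H^{d-1}(\Omega\cap v^\perp)N^{d-1}$. Together with (2.1), this gives
$$\sum_{e\in\partial_NA_N}\big(t(e)-\sigma^\xi(e)\big)=o(N^{d-1})\quad\text{almost surely}.\tag{7.1}$$

Since $|\partial_NA_N|=O(N^{d-1})$, the sequence $A_N/N$ is precompact in $L^1_{\rm loc}$. Let $F$ be a limit point. Let $\chi\ge0$ be smooth, with compact support disjoint from $v^\perp\setminus\Omega$. For $N$ large, the edges of $\partial A_N$ seen by $\chi(\cdot/N)$ all belong to $\partial_NA_N$. We have $\sigma^\zeta-\sigma^\xi\le t-\sigma^\xi$, and the right side is nonnegative. Thus (2.2) and (7.1) give
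$$\int\chi\,(\zeta-\xi)\cdot D\mathbf 1_F\le0$$
for all $\zeta$ in a countable dense subset of $\mathcal W$.

It follows that $n_F\in K(\xi)$ almost everywhere outside $v^\perp$. On $v^\perp$ we have $n_F=\pm v$ almost everywhere. By $(*)$, $F=H(v)$. Therefore $|A_N\triangle H(v)|=o(N^d)$.

Finally, let $\eta>0$, and suppose that $x\in A_N\triangle H(v)$ satisfies $|v\cdot x|\ge\eta N$. The removal argument of Lemma 2.2(2) applies in the cubes centered at $x$ that do not meet $v^\perp$. It gives $|A_N\triangle H(v)|\ge c(\eta N)^d$, which is impossible for $N$ large. ∎

### 7.3. Proof of Corollary 1.3

(1) Let $\xi$ be as in Section 7.2. In a large ball, the integral of $\xi\cdot n_F$ over the reduced boundary of $F$ equals the continuous capacity of $H(v)$. Since $\nu(n_F)\ge\xi\cdot n_F$, the half-space is a minimizer, and every minimizer has its normals in $K(\xi)$. We conclude with $(*)$.

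(2) Let $\mathcal G$ be the group of the lattice symmetries fixing $\mathbf f$. Averaging over $\mathcal G$ a point of $\mathcal W$ that maximizes $\xi\cdot\mathbf f$, we see that $\xi=\nu(\mathbf f)\mathbf f$ belongs to $\mathcal W$. The cone $K(\xi)$ contains $\mathbf f$ and is invariant under $\mathcal G$, which acts irreducibly on $\mathbf f^\perp$. Hence either it equals $\mathbb R_+\mathbf f$, or it spans $\mathbb R^d$. Theorem 1.1 excludes the second case.

In a straight box of axis $\mathbf f$, the constant stream $\xi$ has no flux through the lateral sides. Its flux through any surface separating the bottom from the top is the capacity of a horizontal section. A continuous minimal cutset must therefore have normal $\mathbf f$ almost everywhere, so it is a horizontal section.

(3) The vertices of a polytope are corners. ∎
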